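\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\epf}{\hspace*{\fill}\rule{1ex}{1.4ex}\medskip}
\newcommand{\pf}{\noindent{\em Proof:} }
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\OG}{\mathcal{O}(G)}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ser}[1]{\langle #1\rangle}

\title{Fusion rings for fixed point vertex operator algebras}
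\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let a reductive group $G$ act faithfully on a simple vertex operator superalgebra $V$. We prove that the fusion ring of the $V^G$--modules occurring in $V$ is the representation ring of $G$, and we compute the fusion products of these modules with twisted $V$--modules. No rationality, cofiniteness or tensor category is assumed. The degenerate minimal models at $c=1$ and $c=\frac32$ are rank one cases. In higher rank we obtain fusion rules for simply--laced $\W$--algebras, including those conjectured by Frenkel, Kac, Radul and Wang.
\end{abstract}

\section{Introduction}

Degenerate minimal models were among the first non--rational theories whose fusion rings were computed rigorously. Using singular vectors and Zhu's algebra, Milas \cite{Mi} showed that the Virasoro modules $L(1,\frac{m^2}{4})$ fuse like the irreducible representations of $\mathfrak{sl}_2$, and that the Neveu--Schwarz modules $L(\frac32,\frac{m^2}{2})$ fuse like those of $\mathfrak{osp}(1|2)$. He suggested $\W$--algebras as a next case. Both $L(1,0)$ and $L(\frac32,0)$ are the $SO(3)$--invariants of a larger simple algebra.

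In this paper we show that a realization of this kind is all that is needed. Let $V$ be {\em any} simple vertex operator superalgebra and $G$ {\em any} reductive group acting faithfully and rationally on $V$. Finite and compact groups are included. For a finite--dimensional $G$--module $E$ put $V_E=(E\otimes V)^G$. We prove (Theorem \ref{main} and Corollary \ref{ring}) that
\begin{equation}\label{i1}
V_E\boxtimes V_F\cong V_{E\otimes F}.
\end{equation}
Here $\boxtimes$ is the fusion product of $V^G$--modules, and it is universal for logarithmic intertwining operators into {\em all} weak modules. More generally, for every semisimple $g\in G$ and every weak $g$--twisted $V$--module $N$,
\begin{equation}\label{i2}
V_E\boxtimes N\cong E\otimes N .
\end{equation}
If $N$ is irreducible and carries a compatible action of a reductive cover of the centralizer of $g$, the fusion rules between its $V^G$--constituents are tensor product multiplicities for that cover (Theorem \ref{rules}).

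Formula (\ref{i1}) has long been expected, and it is known under additional hypotheses. The modules $V_E$ were described by Dong, Li and Mason \cite{DLM}. For finite groups, Tanabe \cite{T} gave lower bounds for fusion rules, and Kirillov \cite{Ki} proved a categorical version. For abelian groups see \cite{CM} and \cite{CKLR}.

The closest result is McRae's \cite{Mc}. He proved (\ref{i1}) inside any vertex tensor category of $V^G$--modules containing the $V_E$, {\em provided that such a category exists}. Conversely, he constructed one when the fusion rules are already known, using \cite{Mi} at $c=1$. The theorem is still quoted in this conditional form (see \cite{X}). Suitable categories are now available for the Virasoro and $N=1$ algebras \cite{CJORY}, \cite{CMOY}, for $M(1)^+$ \cite{ALY}, for finite $G$ and $C_2$--cofinite $V$ of CFT type \cite{R}, and whenever the $V_E$ are known to be $C_1$--cofinite \cite{H}. We go beyond these results in three ways.
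\begin{itemize}
\item There is no finiteness hypothesis on $V$ or $V^G$. In particular McRae's category exists for every simple vertex operator algebra (Corollary \ref{tensor}). This cannot be reached through $C_1$--cofiniteness, which may fail even for $G=\Z/2\Z$ (Remark \ref{notc1}).
\item The target of an intertwining operator is arbitrary. It need not be graded or lie in any tensor category.
\item Formula (\ref{i2}) covers twisted sectors of infinite groups, whose constituents are in general not $C_1$--cofinite.
\end{itemize}

As an application, let $\g$ be simply--laced and let $\W$ be its Casimir algebra, of central charge ${\rm rank}\,\g$. For a dominant integral weight $\lambda$ and a {\em complex} weight $\mu$ we obtain (Theorem \ref{walg})
$$L(\lambda)\boxtimes L(\mu)\cong\bigoplus_\nu\ [E(\lambda)\otimes F(\mu):F(\nu)]\ L(\nu),$$
where the multiplicities are those of the subalgebra $\g_\mu\subset\g$ whose roots are integral on $\mu$. For $\g=\mathfrak{sl}_2$ and integral $\mu$ this is the Virasoro theorem of \cite{Mi}. The fusion rules conjectured in \cite{FKRW} for $\W(\mathfrak{gl}_n)$ are a case of (\ref{i1}). The results of \cite{CDN} on $\W$--algebras concern irrational levels and do not include this central charge.

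The proof rests on a formula (Theorem \ref{recon}) which recovers an arbitrary intertwining operator from the vertex operators of $V$. Its model is the identity $b=\sum_i c_i\,{\rm tr}(a_ib)$ for Galois extensions of commutative rings \cite{CHR}, and \cite{Mc} uses a categorical argument of a similar kind. We replace the associativity isomorphism by a formal identity for invariant {\em pairs} of fields, so no convergence is required. Invariant groups of fields, and auxiliary pairs which contract to the vacuum, are also used by Riesen \cite{R} in his work on $C_2$--quotients.

\medskip
\noindent{\em n.b.} McRae allows $V$ to be an abelian intertwining algebra. We treat only superalgebras, and we reach the weight lattices in Section 7 by adding free bosons.

\section{Twisted modules and intertwining operators}

\subsection{Conventions}

Throughout, $V$ is a simple vertex operator superalgebra. It is $\frac12\Z$--graded, with finite--dimensional weight spaces and weights bounded below. The word {\em homogeneous} refers to the parity $|\cdot|$. Submodules are graded by parity. Homomorphisms and intertwining operators are even; odd ones are recovered by reversing the parity of the target.

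Let $G$ be a complex reductive algebraic group, not necessarily connected. We assume that it acts faithfully and rationally on $V$ by automorphisms fixing the conformal vector, and we put $U=V^G$. A compact Lie group acting continuously may be replaced by its complexification. We write $\OG$ for the regular functions on $G$ and $\int dh$ for the normalized invariant integral on $\OG$. We identify $\OG\otimes X$ with the space of regular maps $G\to X$.

For a vector space $X$ let
$$X\ser{y_1,\dots,y_r}=\sum_{s\in\C^r}y_1^{s_1}\cdots y_r^{s_r}\,X[[y_1,\dots,y_r]],$$
where only finite sums are taken. Binomials are expanded in nonnegative powers of the second variable, and $\log(y+t)=\log y+\log(1+t/y)$. Note that $y_1-y_2$ acts invertibly on the iterated space $X\ser{y_1}\ser{y_2}$.

\begin{lemma}\label{inj}
The substitution $y_1=y_2+t$ is injective on $X[\log y_1,\log y_2]\ser{y_1,y_2}$.
\end{lemma}
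\pf The substitution preserves the total degree. The component of total degree $d$ of a series is a finite sum
$$\sum c_{s,p,q}\,y_1^sy_2^{d-s}(\log y_1-\log y_2)^p(\log y_2)^q .$$
With $z=\log(1+t/y_2)$, its image is $y_2^d\sum c_{s,p,q}\,e^{sz}z^p(\log y_2)^q$. The series $e^{sz}z^p$ are linearly independent.
\epf

\subsection{Twisted modules}

Let $g\in G$ be semisimple, possibly of infinite order, and let $N$ be a weak $g$--twisted $V$--module (cf. \cite{L}). Thus $Y_N(a,y)w\in y^{-\alpha}N((y))$ whenever $ga=e^{2\pi i\alpha}a$, and the twisted Jacobi identity holds. We write $Y_N(a,y)=\sum_{s\in\C}a_sy^{-s-1}$. By restriction, $N$ is an untwisted weak $U$--module.

We use two standard consequences of the Jacobi identity. If $k\in\N$ and $t^kY(a,t)b\in V[[t]]$, then
\begin{equation}\label{loc}
(y_1-y_2)^kY_N(a,y_1)Y_N(b,y_2)w=(-1)^{|a||b|}(y_1-y_2)^kY_N(b,y_2)Y_N(a,y_1)w .
\end{equation}
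This series therefore lies in $N\ser{y_1,y_2}$, and
\begin{equation}\label{ass}
\Big[(y_1-y_2)^kY_N(a,y_1)Y_N(b,y_2)w\Big]_{y_1=y_2+t}=t^kY_N(Y(a,t)b,y_2)w .
\end{equation}
For $\xi=\sum a_i\otimes b_i\in V\otimes V$ put
$$Y_N(\xi;y_1,y_2)=\sum Y_N(a_i,y_1)Y_N(b_i,y_2),\qquad \xi(t)=\sum Y(a_i,t)b_i .$$
If $\xi$ is $G$--invariant, then $\xi(t)\in U((t))$.

\begin{lemma}\label{span}
The coefficients of $Y_N(\xi;y_1,y_2)w$ and the coefficients of $Y_N(\xi(t),y)w$ span the same subspace of $N$.
\end{lemma}
\pf Reduce (\ref{ass}) modulo an arbitrary subspace $N'$. Multiplication by $(y_1-y_2)^k$ is injective on $(N/N')\ser{y_1}\ser{y_2}$, and the substitution is injective by Lemma \ref{inj}. So one of the two series vanishes modulo $N'$ if and only if the other does.
\epf

In particular we recover the known fact that the submodule generated by a homogeneous vector $w$ is spanned by the vectors $a_sw$. An irreducible $N$ has countable dimension, so its endomorphisms are scalars. Hence, for an even vector space $R_0$, every submodule of $R_0\otimes N$ has the form $R\otimes N$ with $R\subset R_0$. We call this Schur's lemma.

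\subsection{The fusion product}

Let $W_1,W_2,X$ be weak $U$--modules. An intertwining operator of type $\binom{X}{W_1\ W_2}$ is a linear map
$$\Y(\cdot,x):W_1\otimes W_2\to X[\log x]\{x\}$$
satisfying the Jacobi identity and the $L(-1)$--derivative property. We require that the powers of $x$ in $\Y(w_1,x)w_2$ be bounded below in each coset of $\Z$ (cf. \cite{HLZ}). The terms with powers in one coset again form an intertwining operator. The space of intertwining operators is denoted by $I\binom{X}{W_1\ W_2}$.

\begin{definition}{\em
An operator $\Y_0\in I\binom{W_3}{W_1\ W_2}$ is {\em universal} if the map
$$\Hom_U(W_3,X)\to I\binom{X}{W_1\ W_2},\qquad f\mapsto f\circ\Y_0,$$
is bijective for every weak $U$--module $X$. We then write $W_1\boxtimes W_2\cong W_3$.}
\end{definition}

\begin{remark}\label{sums}{\em
Suppose that $\Y_0$ is a direct sum of operators, with respect to decompositions of $W_3$ and of one of the modules $W_1$, $W_2$. If $\Y_0$ is universal, then so is each summand, because intertwining operators and homomorphisms can be extended by zero. For finite sums the converse also holds.}
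\end{remark}

\section{The Galois property of $V$}

The simplicity of $V$ enters through the following statement.

\begin{proposition}\label{galois}
The maps $h\mapsto (ha)_nc$, where $a,c\in V$ and $n\in\Z$, span $\OG\otimes V$.
\end{proposition}
\pf With pointwise operations, $\OG\otimes V$ is a vertex superalgebra. It contains two copies of $V$: the subalgebra $V'$ of maps $h\mapsto ha$, and the subalgebra $V''$ of constant maps. Let $S$ be the span in question, that is, the span of the products $a'_nc''$ with $a'\in V'$ and $c''\in V''$.

Since $L(-1)$ is a derivation preserving $V'$ and $V''$, skew--symmetry shows that $S$ is also the span of the products $c''_na'$. By Lemma \ref{span}, $S$ is stable under the modes of both $V'$ and $V''$. Hence $S$ is the subalgebra generated by $V'$ and $V''$.

By Schur's lemma for $V''$, we have $S=R\otimes V$ for a subspace $R\subset\OG$. As $S$ is a subalgebra, $R$ is a unital subalgebra. As $V'\subset S$, it contains all matrix coefficients of $V$. The automorphism $\tau$ of $\OG\otimes V$ given by $(\tau F)(h)=hF(h^{-1})$ interchanges $V'$ and $V''$, so it preserves $S$. Applying it to $R\otimes\vac$, we see that $R$ is stable under $h\mapsto h^{-1}$.

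Some finite--dimensional submodule of $V$ is faithful. Its matrix coefficients, together with those of its dual, generate $\OG$. Therefore $R=\OG$.
\epf

\section{Invariant pairs of fields}

Fix a weak $g$--twisted $V$--module $N$, a weak $U$--module $X$, and an intertwining operator $\Y\in I\binom{X}{V\ N}$ of $U$--modules. In this section we assume that all powers of $x$ in $\Y$ lie in one coset of $\Z$. Put $\tilde X=X[\log x]$, so that $\Y(c,x)w\in\tilde X\ser{x}$.

\subsection{A Jacobi identity for pairs}

\begin{lemma}\label{one}
Let $c\in V$ be homogeneous, let $v_1,\dots,v_r\in U$ have the same parity $|v|$, and let $m_j\in\N$. Suppose that $q(t)=\sum_jt^{m_j}Y(v_j,t)c$ lies in $V[[t]]$. Then, for $w\in N$,
$$\sum_j(y-x)^{m_j}Y_X(v_j,y)\Y(c,x)w=(-1)^{|v||c|}\sum_j(y-x)^{m_j}\Y(c,x)Y_N(v_j,y)w .$$
This series $F(x,y)$ lies in $\tilde X\ser{x,y}$, and $F(x,x+t)=\Y(q(t),x)w$.
\end{lemma}
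\pf Multiply the Jacobi identity for $v_j$ and $c$ by $t^{m_j}$ and sum over $j$. The right hand side becomes $x^{-1}\delta\big(\frac{y-t}{x}\big)\Y(q(t),x)w$, which has no negative powers of $t$. Taking $\Res_t$ gives the first equality. Its left side is truncated below in $x$ and its right side in $y$, so $F\in\tilde X\ser{x,y}$.

The left hand side of the summed Jacobi identity now equals $y^{-1}\delta\big(\frac{x+t}{y}\big)F(x,y)$. Taking $\Res_y$ gives the last assertion.
\epf

We want the same statement with $v_j$ replaced by an invariant pair $\xi$. The algebra $V$ does not act on $X$, so there is no operator $Y_X(\xi;y_1,y_2)$. However, its Taylor coefficients along the diagonal do act, and this is enough.

Let $A\subset V$ be a finite--dimensional graded subspace. Choose $k\in\N$ such that
\begin{equation}\label{kk}
t^kY(a,t)a'\in V[[t]]\qquad\mbox{for all }a,a'\in A .
\end{equation}

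\begin{proposition}\label{two}
Let $c\in A$ and $\xi\in A\otimes A$ be homogeneous, with $\xi$ invariant under $G$. For $w\in N$ put
\begin{align*}
\Phi(x,y_1,y_2)&=(-1)^{|\xi||c|}(y_1-y_2)^k(y_1-x)^k(y_2-x)^k\,\Y(c,x)Y_N(\xi;y_1,y_2)w,\\
\Psi(t_1,t_2)&=(t_1-t_2)^kt_1^kt_2^k\,Y(\xi;t_1,t_2)c .
\end{align*}
Then $\Psi\in V[[t_1,t_2]]$, $\Phi\in\tilde X\ser{x,y_1,y_2}$, and
\begin{equation}\label{pair}
\Phi(x,x+t_1,x+t_2)=\Y(\Psi(t_1,t_2),x)w .
\end{equation}
\end{proposition}
\pf The claim about $\Psi$ follows from (\ref{loc}) and (\ref{kk}). Write $t^k\xi(t)=\sum_{n\ge0}v_nt^n$. The vectors $v_n$ lie in $U$ and have parity $|\xi|$. By (\ref{ass}), applied to the module $V$, we have $\Psi(t_2+t,t_2)=\sum_m\Psi_m(t_2)t^m$, where
$$\Psi_m(t_2)=\sum_{j=0}^{\min(k,m)}\binom kj t_2^{2k-j}\,Y(v_{m-j},t_2)c .$$
Since $\Psi$ is a power series, $\Psi_m(t_2)\in V[[t_2]]$.

By (\ref{loc}), the coefficient of each power of $x$ in $\Phi$ lies in $\tilde X\ser{y_1,y_2}$, with lower bounds independent of that power. So we may substitute $y_1=y_2+t$ in each of these coefficients. By (\ref{ass}) the result is $\sum_m\Phi_m(x,y_2)t^m$, where
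$$\Phi_m(x,y_2)=(-1)^{|\xi||c|}\sum_{j=0}^{\min(k,m)}\binom kj(y_2-x)^{2k-j}\,\Y(c,x)Y_N(v_{m-j},y_2)w .$$
Lemma \ref{one} applies with $q=\Psi_m$ and gives
\begin{align}
\Phi_m(x,y_2)&=\sum_{j=0}^{\min(k,m)}\binom kj(y_2-x)^{2k-j}\,Y_X(v_{m-j},y_2)\Y(c,x)w,\label{left}\\
\Phi_m(x,x+t_2)&=\Y(\Psi_m(t_2),x)w .\label{iter}
\end{align}

Choose $s$ with $\Y(c,x)w\in x^s\tilde X[[x]]$. By (\ref{left}), only the powers $x^{s+n}$ with $n\in\N$ occur in $\Phi_m$. This bound {\em does not depend on $m$}. By Lemma \ref{inj}, applied to the coefficient of each remaining power of $x$, the same bound holds for $\Phi$. Hence $\Phi\in\tilde X\ser{x,y_1,y_2}$.

Both sides of (\ref{pair}) are now well--defined power series in $t_1,t_2$. By (\ref{iter}) they agree after the invertible change of variables $t_1=t_2+t$.
\epf

\subsection{The reconstruction formula}

Let $B\subset V$ be a finite--dimensional graded $G$--submodule. Choose $\varphi\in\OG$ with
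\begin{equation}\label{proj}
\int\varphi(h)\,hb\,dh=b\qquad(b\in B).
\end{equation}
For instance, take $\varphi(h)=\sum\dim E\cdot{\rm tr}_E(h^{-1})$, summed over the irreducible $E$ occurring in $B$. By Proposition \ref{galois} there are finitely many $a_i,c_i\in V$ and $n_i\in\Z$ such that
\begin{equation}\label{basis}
\sum_i(ha_i)_{n_i}c_i=\varphi(h)\vac\qquad(h\in G).
\end{equation}
Taking even parts, we may assume that $a_i$ and $c_i$ are homogeneous of the same parity $p_i$. Let $A$ be the $G$--submodule generated by $B$ and all $a_i,c_i$, and choose $k$ as in (\ref{kk}). For $b\in B$ and $w\in N$ define
\begin{align*}
\xi_i(b)&=\int ha_i\otimes hb\,dh\ \in(A\otimes A)^G,\\
Z_i(x,y_1,y)&=(y_1-x)^k\,\Y(c_i,x)Y_N(\xi_i(b);y_1,y)w .
\end{align*}

\begin{theorem}\label{recon}
We have $Z_i\in\tilde X\ser{x,y_1}\ser{y}$, and
\begin{equation}\label{formula}
\Y(b,y)w=\sum_i(-1)^{p_i}\Res_t\,t^{n_i-k}Z_i(x,x+t,y).
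\end{equation}
In particular $\Y(b,y)w$ contains no $\log y$.
\end{theorem}
\pf We may assume that $b$ is homogeneous. Let $\Phi_i$ and $\Psi_i$ be the series of Proposition \ref{two} for $c_i$ and $\xi_i(b)$. Then
\begin{equation}\label{phiz}
\Phi_i(x,y_1,y)=(-1)^{p_i+p_i|b|}(y_1-y)^k(y-x)^kZ_i(x,y_1,y).
\end{equation}
A priori $Z_i$ lies in $\tilde X\ser{x}\ser{y_1}\ser{y}$. On this space $(y_1-y)^k(y-x)^k$ has an inverse in $\C[x^{\pm1},y_1^{\pm1}][[y]]$. Since $\Phi_i\in\tilde X\ser{x,y_1,y}$, the first claim follows.

Write
$$\Phi_i(x,x+t,y)=\sum_{j\ge0}\Phi_{ij}(x,y)t^j,\qquad \Phi_{ij}\in\tilde X\ser{x,y},$$
and define Laurent polynomials $\gamma_{ij}(u)$ by
$$t^{n_i-k}u^{-k}(-u+t)^{-k}=\sum_{j\in\Z}\gamma_{ij}(u)\,t^{-j-1}.$$
Only finitely many $\gamma_{ij}$ with $j\geq0$ are nonzero. Substitute $y_1=x+t$ in (\ref{phiz}). This gives an identity of power series in $t$ with coefficients in $\tilde X\ser{x}\ser{y}$, where $y-x$ is invertible. So the right hand side of (\ref{formula}) equals
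$$Z(x,y)=\sum_i(-1)^{p_i|b|}\sum_{j\ge0}\gamma_{ij}(y-x)\,\Phi_{ij}(x,y).$$
Choose $l\in\N$ such that $u^l\gamma_{ij}(u)$ is a polynomial for all $i$ and all $j\ge0$. Then $K(x,y)=(y-x)^lZ(x,y)$ lies in $\tilde X\ser{x,y}$, and we may substitute $y=x+u$ in it.

By (\ref{pair}), $\sum_j\Phi_{ij}(x,x+u)t^j=\Y(\Psi_i(t,u),x)w$. By (\ref{loc}),
$$\Psi_i(t,u)=(-1)^{p_i|b|}(t-u)^kt^ku^k\int Y(hb,u)Y(ha_i,t)c_i\,dh,$$
where the integral belongs to $V((u))((t))$. Computing in that space, and using (\ref{basis}) and (\ref{proj}), we get
\begin{align*}
&\sum_i(-1)^{p_i|b|}\Res_t\,t^{n_i-k}u^{-k}(-u+t)^{-k}\Psi_i(t,u)\\
&\qquad=\int Y(hb,u)\sum_i(ha_i)_{n_i}c_i\,dh=\int\varphi(h)Y(hb,u)\vac\,dh=e^{uL(-1)}b .
\end{align*}
Together with the $L(-1)$--derivative property, this gives
$$K(x,x+u)=u^l\,\Y(e^{uL(-1)}b,x)w=u^l\,\Y(b,x+u)w .$$
By Lemma \ref{inj}, $K(x,y)=(y-x)^l\Y(b,y)w$. Cancelling $(y-x)^l$ in the space $X[\log x,\log y]\ser{x}\ser{y}$ proves (\ref{formula}). The right hand side of (\ref{formula}) does not involve $\log y$.
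\epf

\section{Computation of the fusion products}

Let $N$ be a weak $g$--twisted $V$--module. Since $G$ commutes with $U$, the formula
$$\big(\Y_0(a,y)w\big)(h)=Y_N(ha,y)w$$
defines an intertwining operator of $U$--modules of type $\binom{\OG\otimes N}{V\ \ N}$.

\begin{proposition}\label{regular}
The operator $\Y_0$ is universal, so $V\boxtimes N\cong\OG\otimes N$.
\end{proposition}
\pf Let $S$ be the span of the coefficients of $\Y_0$. For $a,c\in V$ and $w\in N$, the coefficients of $h\mapsto Y_N(ha,y_1)Y_N(c,y_2)w$ lie in $S$. Apply (\ref{ass}) with an exponent $k$ independent of $h$. It shows that the coefficients of $h\mapsto Y_N((ha)_nc,y)w$ lie in $S$ as well. By Proposition \ref{galois}, $S$ contains $\varphi\otimes w$ for every $\varphi\in\OG$. Thus $S=\OG\otimes N$, and $f\mapsto f\circ\Y_0$ is injective.

Now let $\Y\in I\binom{X}{V\ N}$. Theorem \ref{recon} applies to each coset component of $\Y$, so $\Y$ contains no logarithms. Write $[y^s]$ for the coefficient of $y^s$. We claim that, for finite sums,
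\begin{equation}\label{kernel}
\sum_j[y^{s_j}]\,\Y_0(b_j,y)w_j=0\quad\Longrightarrow\quad\sum_j[y^{s_j}]\,\Y(b_j,y)w_j=0 .
\end{equation}
Choose $B$ containing all the $b_j$, so that the same data $a_i,c_i,n_i,k$ serve for every $j$. The hypothesis says that $\sum_j[y^{s_j}]Y_N(hb_j,y)w_j=0$ for all $h\in G$. Therefore, for each $i$,
$$\sum_j[y^{s_j}]\,Y_N(\xi_i(b_j);y_1,y)w_j=\int Y_N(ha_i,y_1)\sum_j[y^{s_j}]\,Y_N(hb_j,y)w_j\,dh=0 .$$
Formula (\ref{formula}) gives the conclusion of (\ref{kernel}) for each coset component of $\Y$, and hence for $\Y$.

By (\ref{kernel}) there is an even linear map $f:\OG\otimes N\to X$ with $\Y=f\circ\Y_0$. For homogeneous $v\in U$ and $b\in V$, both $\Y$ and $\Y_0$ satisfy the commutator formula
$$v_n\Y(b,y)w=(-1)^{|v||b|}\Y(b,y)v_nw+\sum_{j\ge0}\binom nj y^{n-j}\Y(v_jb,y)w .$$
So $f$ commutes with $v_n$ on $S=\OG\otimes N$.
\epf

Let $C$ be the centralizer of $g$ in $G$, and let $\pi:H\to C$ be a homomorphism from a reductive group $H$. We call $N$ {\em $H$--equivariant} if $H$ acts rationally on $N$ by even operators and
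$$\eta\,Y_N(a,y)\,\eta^{-1}=Y_N(\pi(\eta)a,y)\qquad(\eta\in H,\ a\in V).$$
For a finite--dimensional $H$--module $\sigma$ we then have a $U$--module
$$N_\sigma=(\sigma\otimes N)^H=\Hom_H(\sigma^*,N).$$
The modules $V_E$ are the case $N=V$, $g=1$, $H=G$. We regard $G$--modules as $H$--modules through $\pi$.

\begin{theorem}\label{main}
Let $E$ be a finite--dimensional $G$--module and let $N$ be a weak $g$--twisted $V$--module. For $u=\sum e_i\otimes a_i\in V_E$ put
$$\Y_E(u,y)w=\sum e_i\otimes Y_N(a_i,y)w .$$
\begin{itemize}
\item[(a)] The operator $\Y_E$ is universal, so $V_E\boxtimes N\cong E\otimes N$.
\item[(b)] If $N$ is $H$--equivariant, then $V_E\boxtimes N_\sigma\cong N_{E\otimes\sigma}$ for every finite--dimensional $H$--module $\sigma$. The universal operator is induced by $\Y_E$.
\item[(c)] In particular, $V_E\boxtimes V_F\cong V_{E\otimes F}$ for all finite--dimensional $G$--modules $E$ and $F$.
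\end{itemize}
\end{theorem}
\pf (a) By Remark \ref{sums} it suffices to treat irreducible $E$. For $\epsilon\in E^*$ define $\iota_\epsilon:E\to\OG$ by $\iota_\epsilon(e)(h)=\epsilon(h^{-1}e)$. Let $E$ run over the irreducible $G$--modules and $\epsilon$ over a basis of $E^*$. Then
$$V=\bigoplus_{E,\epsilon}(\epsilon\otimes1)V_E,\qquad\OG=\bigoplus_{E,\epsilon}\iota_\epsilon(E),$$
and the maps $\epsilon\otimes1$ and $\iota_\epsilon$ are injective on $V_E$ and $E$ respectively. For $u\in V_E$ we have $(1\otimes h)u=(h^{-1}\otimes1)u$, whence
$$\Y_0((\epsilon\otimes1)u,y)w=(\iota_\epsilon\otimes1)\Y_E(u,y)w .$$
So $\Y_E$ is a direct summand of $\Y_0$. Apply Proposition \ref{regular} and Remark \ref{sums}.

(b) Apply (a) to the twisted module $\sigma\otimes N$. Let $H$ act diagonally on $\sigma\otimes N$ and on $E\otimes\sigma\otimes N$. Since $u\in V_E$ is invariant, $\Y_E(u,y)$ commutes with $H$. Hence $\Y_E$ is the direct sum of its restrictions to the isotypic components. By Remark \ref{sums}, its restriction to the invariants is universal.

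(c) Take $N=V$ and $H=G$ in (b).
\epf

\section{Fusion rules and the fusion ring}

To read off fusion rules we need the modules $N_\sigma$ to be irreducible. This is known for $N=V$ \cite{DLM} and for finite groups \cite{DY}, \cite{MT}, and the averaging argument below comes from those papers. For infinite groups we must also pass from $V^C$ to the smaller algebra $U$.

\begin{lemma}\label{centralizer}
Let $N$ be a weak $g$--twisted module, $w\in N$ and $v\in V^C$. Every vector $v_sw$ is a finite sum of vectors $v'_nw$ with $v'\in U$.
\end{lemma}
\pf The conjugacy class of $g$ is closed in $G$ \cite[Theorem 9.2]{Bo} and isomorphic to $G/C$. So the map $\gamma g\gamma^{-1}\mapsto\gamma v$ extends to a regular map $F:G\to V$. After averaging, we may assume that $F$ is invariant under the action $(\gamma F)(h)=\gamma F(\gamma^{-1}h\gamma)$. We still have $F(g)=v$.

The maps $V\otimes V\to\OG\otimes V$ given by $a\otimes c\mapsto(h\mapsto(ha)_nc)$ are equivariant for this action. By Proposition \ref{galois} and complete reducibility, $F$ is a sum of images of {\em invariant} tensors. Evaluating at $g$, we see that $v$ is a sum of coefficients of series $((g\otimes1)\xi)(t)$ with $\xi\in(V\otimes V)^G$.

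The series $Y_N((g\otimes1)\xi;y_1,y_2)w$ is obtained from $Y_N(\xi;y_1,y_2)w$ by multiplying the coefficient of $y_1^s$ by $e^{-2\pi is}$. So their coefficients span the same space. By Lemma \ref{span}, the same is true of $Y_N(((g\otimes1)\xi)(t),y)w$ and $Y_N(\xi(t),y)w$. Finally, $\xi(t)\in U((t))$.
\epf

\begin{theorem}\label{rules}
Let $N$ be an irreducible $H$--equivariant $g$--twisted module, with $\pi(H)=C$. The nonzero modules $N_\sigma$ with $\sigma$ irreducible are irreducible and pairwise non--isomorphic $U$--modules. For two such modules,
$$\dim I\binom{N_\tau}{V_E\ \ N_\sigma}=\dim\Hom_H(E\otimes\sigma,\tau).$$
\end{theorem}
\pf Let $D$ be a finite--dimensional $H$--module and let $\phi,\psi\in\Hom_H(D,N)$, with $\phi$ injective and homogeneous. We claim that $\psi=T\phi$ for some finite sum $T$ of modes of $U$.

By Schur's lemma, the $V$--submodule of $D^*\otimes N$ generated by $\phi$ is $R\otimes N$ for some $R\subset D^*$. Injectivity of $\phi$ forces $R=D^*$. Hence $\psi=\sum_j(a_j)_{s_j}\phi$ for some $a_j\in V$. Since $\phi$ and $\psi$ are $H$--invariant, averaging over $H$ allows us to take $a_j\in V^C$. The claim follows from Lemma \ref{centralizer}, applied to $D^*\otimes N$.

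With $D=\sigma^*$, the claim says that every nonzero homogeneous vector generates $N_\sigma$. Next suppose that $\theta:N_\sigma\to N_\tau$ is an isomorphism and $\sigma\not\cong\tau$. Pick a homogeneous $\phi_1\ne0$ in $N_\sigma$, and take
$$D=\sigma^*\oplus\tau^*,\qquad\phi=(\phi_1,\theta\phi_1),\qquad\psi=(0,\theta\phi_1).$$
Then $T\phi_1=0$ and $T\theta\phi_1\neq0$, a contradiction.

The formula now follows from Theorem \ref{main}(b) by decomposing $E\otimes\sigma$ into irreducibles.
\epf

Every $V_E$ with $E\ne0$ is nonzero, because $V_E\boxtimes V\cong E\otimes V$. So we obtain the following.

\begin{corollary}\label{ring}
Let $\mathcal A$ be the free abelian group on the isomorphism classes of irreducible $V^G$--submodules of $V$, with the product
$$[W_1]\times[W_2]=\sum_{[W_3]}\dim I\binom{W_3}{W_1\ W_2}\,[W_3].$$
Then $[E]\mapsto[V_E]$ is an isomorphism from the representation ring of $G$ onto $\mathcal A$. Moreover, an intertwining operator of type $\binom{X}{V_E\ V_F}$, with $X$ any weak module, contains no logarithms, and its coefficients span a finite direct sum of irreducible $V^G$--submodules of $V$.
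\end{corollary}

McRae \cite[Section 4]{Mc} proved the following for a simple vertex operator algebra. Suppose that all intertwining operators among the $V_E$ come from $G$--homomorphisms $E_1\otimes E_2\to E_3$. Then the $V_E$ form a vertex tensor category, braided equivalent to ${\rm Rep}\,G$. Theorems \ref{main} and \ref{rules} verify this hypothesis.

\begin{corollary}\label{tensor}
For every simple vertex operator algebra $V$ and every $G$ as above, the modules $V_E$ form a rigid symmetric vertex tensor category, equivalent to ${\rm Rep}\,G$.
\end{corollary}

\begin{remark}\label{notc1}{\em
The modules $V_E$ need not be $C_1$--cofinite. Let $V$ be the vacuum module of $\W_{1+\infty}$ with $c\notin\Z$. It is simple and freely generated by fields $J^l$ of weight $l+1$, $l\in\N$ (see \cite{FKRW}). Charge conjugation is an involution fixing the conformal vector $\omega(\frac12)$ of \cite{FKRW}, and it sends $J^l$ to $(-1)^{l+1}J^l$ modulo derivatives. The $C_1$--quotient of the $V^+$--module $V^-$ maps onto the $(-1)$--eigenspace of $V/C_1(V)$, which has the infinite basis $J^0,J^2,J^4,\dots$. Nevertheless $V^-\boxtimes V^-\cong V^+$.}
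\end{remark}

\section{Degenerate models}

\subsection{Free fermions}

Let $V$ be generated by three neutral free fermions and let $G=SO(3)$. Then $V^G=L(\frac32,0)$, and the $(2j+1)$--dimensional representation corresponds to $L(\frac32,\frac{j^2}{2})$, with lowest weight vector of parity $j$ (see \cite{CMOY}). Theorem \ref{main}(c) gives
$$L\Big(\frac32,\frac{r^2}{2}\Big)\boxtimes L\Big(\frac32,\frac{q^2}{2}\Big)\cong\bigoplus_{j=|r-q|}^{r+q}L\Big(\frac32,\frac{j^2}{2}\Big).$$
This is the $N=1$ theorem of \cite{Mi}, now with arbitrary weak targets.

Next let $V$ be generated by $n$ pairs of charged free fermions and let $G=GL_n$. By the duality of \cite[Section 6]{FKRW}, $V^G$ is $\W(\mathfrak{gl}_n)$ with central charge $n$. Its integral primitive module $V(\mathbf r)$ is the multiplicity space of the irreducible $GL_n$--module $E(\mathbf r)$ of highest weight $\mathbf r$. Corollary \ref{ring} proves \cite[Conjecture 6.1]{FKRW}, with fusion rules understood as dimensions of spaces of intertwining operators.

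\begin{corollary}
For all dominant integral weights $\mathbf r,\mathbf s,\mathbf t$ of $GL_n$,
$$\dim I\binom{V(\mathbf t)}{V(\mathbf r)\ \ V(\mathbf s)}=[E(\mathbf r)\otimes E(\mathbf s):E(\mathbf t)].$$
\end{corollary}

\subsection{Simply--laced $\W$--algebras}

Let $\g$ be a simple simply--laced Lie algebra of rank $r$, with positive roots $\Delta_+$, root lattice $Q$ and weight lattice $P$. We identify $\h$ with $\h^*$ so that roots have square length $2$. Let $\W\subset V_Q$ be the subalgebra of $\g$--invariants. It has central charge $r$ and lies in the Heisenberg algebra $M(1)$ of $\h$. For $\g=\mathfrak{sl}_n$ it is the principal $\W$--algebra \cite[Section 4]{FKRW}, and for $\g=\mathfrak{sl}_2$ it is $L(1,0)$ \cite{DG}.

For $\mu\in\h$, let $L(\mu)$ be the $\W$--submodule of the Fock module $M(1,\mu)$ generated by the lowest weight vector $e^\mu$. Let $\Delta_\mu$ be the set of roots $\alpha$ with $(\alpha,\mu)\in\Z$, and put
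$$\g_\mu=\h\oplus\bigoplus_{\alpha\in\Delta_\mu}\g_\alpha .$$
Call $\nu\in\mu+P$ {\em dominant} if $(\nu,\alpha)\ge0$ for all $\alpha\in\Delta_\mu\cap\Delta_+$. In that case let $F(\nu)$ be the finite--dimensional irreducible $\g_\mu$--module of highest weight $\nu$. The Weyl group fixes $\W$, so $L(\mu)$ depends only on the orbit of $\mu$, and every orbit contains a dominant weight.

\begin{theorem}\label{walg}
Let $\lambda\in P$ be dominant, with irreducible $\g$--module $E(\lambda)$, and let $\mu\in\h$ be dominant. Then $L(\mu)$ is irreducible and
$$L(\lambda)\boxtimes L(\mu)\cong\bigoplus_\nu\ [E(\lambda)\otimes F(\mu):F(\nu)]\ L(\nu),$$
where $\nu$ runs over the dominant weights in $\lambda+\mu+Q$.
\end{theorem}
\pf {\em The algebra $V$.} Let $\varpi_1,\dots,\varpi_r$ be the fundamental weights. For a large integer $m$, the matrix $(2m\delta_{ij}-(\varpi_i,\varpi_j))$ is positive definite. Let $\kk$ be a space orthogonal to $\h$, with a basis $\varpi_1',\dots,\varpi_r'$ having this Gram matrix. Extend $\varpi_i\mapsto\varpi_i'$ additively to $P$. Then
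$$\Lambda=\{\beta+\gamma+\gamma':\ \beta\in Q,\ \gamma\in P\}$$
is a positive definite even lattice with $\Lambda\cap\h=Q$.

Put $V=V_\Lambda$. The zero modes of $\g\oplus\kk$ integrate to a faithful action of the connected reductive group $G$ with weight lattice $\Lambda$. We have $U=\W\otimes M_\kk(1)$, where $M_\kk(1)$ is the Heisenberg algebra of $\kk$. The derived group of $G$ is simply connected, because $\Lambda$ projects onto $P$.

{\em The twisted module.} Let $g=\exp(-2\pi i\mu)$. By Steinberg's theorem \cite{St} its centralizer $C$ is connected, with Lie algebra $\g_\mu\oplus\kk$. The usual lattice vertex operators make $N=V_{\Lambda+\mu}$ an irreducible $g$--twisted module; it is obtained from $V$ by Li's $\Delta$--operator \cite{L}.

Write $\mu=\mu_1+\mu_2$, with $\mu_1$ in the span of $\Delta_\mu$ and $\mu_2$ orthogonal to $\Delta_\mu$. Then $\mu_1\in\mathbb{Q}\Lambda$, and $\mu_2$ is a character of $\g_\mu\oplus\kk$. Let this Lie algebra act on $N$ by zero modes, shifted by $-\mu_2$. The action is locally finite, with weights in $\Lambda+\mu_1$. It integrates to the finite connected cover $H$ of $C$ with weight lattice $\Lambda+\Z\mu_1$. By the commutator formula, $N$ is $H$--equivariant.

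{\em The multiplicity spaces.} Let $\gamma\in P$ and let $\nu\in\gamma+\mu+Q$ be dominant. Let $\sigma$ be dual to the irreducible $H$--module of highest weight $\nu+\gamma'-\mu_2$. Then $N_\sigma$ is the space of highest weight vectors in $M(1,\nu)\otimes M_\kk(1,\gamma')$.

This space contains $e^{\nu+\gamma'}$. Indeed, zero modes preserve the conformal weight, while for $\alpha\in\Delta_\mu\cap\Delta_+$ the lowest conformal weight of $M(1,\nu+\alpha)$ exceeds that of $M(1,\nu)$ by $(\nu,\alpha)+1>0$. By Theorem \ref{rules}, $N_\sigma$ is irreducible. Hence $N_\sigma=L(\nu)\otimes M_\kk(1,\gamma')$, and $L(\nu)$ is irreducible.

The same argument with $\mu=0$ gives $V_E=L(\lambda)\otimes M_\kk(1,\lambda')$ for $E^*=E(\lambda)\otimes\C_{\lambda'}$. Denote by $W_3$ the direct sum in the statement. Theorem \ref{main}(b) now yields
$$\big(L(\lambda)\otimes M_\kk(1,\lambda')\big)\boxtimes\big(L(\mu)\otimes M_\kk(1)\big)\cong W_3\otimes M_\kk(1,\lambda').$$

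{\em Removing the extra bosons.} Lattice vertex operators are tensor products of an $\h$--part and a $\kk$--part. So the universal operator above has the form $\Y_1\otimes\mathcal I$. Here $\Y_1\in I\binom{W_3}{L(\lambda)\ L(\mu)}$, and $\mathcal I$ is the standard operator of type $\binom{M_\kk(1,\lambda')}{M_\kk(1,\lambda')\ M_\kk(1)}$.

Let $X$ be a weak $\W$--module and let $\Y\in I\binom{X}{L(\lambda)\ L(\mu)}$. Then $\Y\otimes\mathcal I$ factors through $\Y_1\otimes\mathcal I$ by a unique $U$--homomorphism
$$W_3\otimes M_\kk(1,\lambda')\to X\otimes M_\kk(1,\lambda').$$
By Schur's lemma this homomorphism is $f\otimes1$ with $f\in\Hom_\W(W_3,X)$. Since $\mathcal I\ne0$, the factorization is equivalent to $\Y=f\circ\Y_1$. So $\Y_1$ is universal.
\epf

For $\mu\in P$ we have $\g_\mu=\g$, so the degenerate modules $L(\lambda)$ fuse like the irreducible representations of $\g$. For $\g=\mathfrak{sl}_2$ we have $L(m\varpi_1)=L(1,\frac{m^2}{4})$, and we recover the Virasoro theorem of \cite{Mi}. At the other extreme, if $\Delta_\mu$ is empty, the fusion product is $\bigoplus_\beta L(\mu+\beta)$, summed over the weights $\beta$ of $E(\lambda)$ with their multiplicities.

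\section{Future work and open problems}

\begin{itemize}
\item Does every irreducible $V^G$--module with weights bounded below occur in a twisted $V$--module? If so, formula (\ref{i2}) would control the action of the fusion ring on all of them. Twisted modules for non--semisimple $g$ may have to be allowed.
\item Compute the fusion product over $V^G$ of two twisted modules when $G$ is infinite. Our argument requires one of the factors to lie in $V$.
\item Extend Proposition \ref{two} to abelian intertwining algebras. This would remove the hypothesis of \cite{Mc} in its full generality.
\end{itemize}

\end{document}
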